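\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\SH}{\mathcal{SH}}
\newcommand{\DM}{\mathcal{DM}}
\newcommand{\kM}{k^{M}}
\newcommand{\K}{\mathbf{K}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\pf}[1]{\langle\!\langle #1\rangle\!\rangle}

\title{Motivic nilpotence, elliptic curves and valuations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study smash nilpotence in the zero line of the motivic sphere spectrum when the source is a variety rather than a sphere. Over an algebraically closed field of characteristic not $2$, we determine all nilpotent mod $2$ cohomology classes on products of elliptic curves: nilpotence is detected by the valuations of the base field. Over $\C$ the answer is therefore arithmetic. There are non-nilpotent maps $b(p)$, one for each odd prime $p$, such that $b(p)\wedge b(q)$ is nilpotent for $p\neq q$. The group $H^n(E^n,\Z/2)$ dies at the generic point for large $n$ if and only if $j(E)$ is an algebraic integer and $E$ is supersingular at all places above $2$. The main tool is a Nullstellensatz for symbols, valid modulo any prime invertible in the base field. We also obtain a membership criterion for a family of thick ideals of motives.
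\end{abstract}

\section{Introduction}

Let $k$ be an algebraically closed field, let $\ell$ be a prime invertible in $k$, and let $\SH(k)$ be the motivic stable homotopy category. In topology, nilpotence is governed by the theorems of Nishida \cite{N}, Devinatz--Hopkins--Smith \cite{DHS} and Hopkins--Smith \cite{HS}. Hornbostel \cite{Ho} explains how the elements $\eta$ and $\mu_9$ break their naive motivic analogues. This leaves the problem of finding out what does detect nilpotence in $\SH(k)$. Much has been learned about cellular spectra, see e.g.\ \cite{AM}, \cite{Gh}, \cite{BH} and the survey \cite{Mr}. Outside the cellular subcategory there are constructions of prime ideals, notably by Du and Vishik \cite{DV}, \cite{Vi}. Criteria which force a map to be nilpotent are much scarcer. In this article we prove such a criterion for a family of non-cellular sources.

We work in the zero line of the sphere spectrum, which by Morel \cite{Mo} is the Milnor--Witt $K$-theory sheaf $\underline K^{MW}_*$. Its sections over the base field are well understood. Zibrowius settles Nishida nilpotence for them in the appendix of \cite{Ho}, Thornton \cite{Th} lists their homogeneous primes, and Heller and Ormsby \cite{HO} lift these to thick ideals. Modulo $\eta$ and $\ell$, these sections form just the field $\Z/\ell$. Sections over other varieties are a different matter. Put
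$$\underline k^M_*=\underline K^{MW}_*/(\eta,\ell)=\underline K^M_*/\ell ,$$
and let $\K$ be the corresponding motivic ring spectrum. For $X$ smooth and connected we have
$$[\Sigma^\infty_T X_+,\Sigma^{n,n}\K]=H^0(X,\underline k^M_n)\subset \kM_n(k(X)).$$
As in \cite{DHS}, we call such a map $x$ \emph{nilpotent} if some smash power
$$x^{\wedge m}:\Sigma^\infty_T X^m_+\to\Sigma^{mn,mn}\K$$
is zero. By the norm residue theorem \cite{Vo}, every class $x\in H^n_{\text{\'et}}(X,\Z/\ell)$ defines such a map, once a primitive $\ell$-th root of unity $\zeta$ is fixed. It is nilpotent if and only if some external power of $x$ vanishes on a dense open subset of $X^m$. We do not confuse this with ordinary powers, which vanish for reasons of dimension when $n>0$.

\medskip

For $\lambda\in k\setminus\{0,1\}$, let $C_\lambda$ be the smooth projective curve with function field
$$k(C_\lambda)=k(w)\bigl(\sqrt[\ell]{1-w},\ \sqrt[\ell]{1-\lambda/w}\bigr).$$
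The covering $w:C_\lambda\to\mathbb P^1$ has ramification index $\ell$ over $0$ and $\infty$. So the symbol $\{w\}$ is unramified, and it defines a map
$$b(\lambda):\Sigma^\infty_T (C_\lambda)_+\to\Sigma^{1,1}\K .$$
Valuations of $k$ may be trivial or of any rank. We say that $\lambda$ is \emph{small} at a valuation $v$ if
$$v(\lambda)>0\quad\text{and}\quad v(\lambda)\geq 2\ell\, v(1-\zeta).$$
The second condition matters only in residue characteristic $\ell$. For $\ell=2$ it reads $v(\lambda)\geq v(16)$. We write $\Z[a_1,\dots,a_n]$ for the subring of $k$ generated by elements $a_i$.

\begin{theorem}\label{thmA}
Let $\lambda_1,\dots,\lambda_n\in k\setminus\{0,1\}$ and $b=b(\lambda_1)\wedge\dots\wedge b(\lambda_n)$.

(i) If the $\lambda_i$ generate the unit ideal of $\Z[\lambda_1,\dots,\lambda_n]$, then $b$ is nilpotent.

(ii) If all $\lambda_i$ are small at a common valuation of $k$, then $b$ is not nilpotent.

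(iii) If $\mathrm{char}(k)>0$, the converses of (i) and (ii) hold.

(iv) If $\ell=2$, the converse of (ii) holds. Equivalently, $b$ is nilpotent if and only if the $\lambda_i$ generate the unit ideal of $\Z[\lambda_1/16,\dots,\lambda_n/16]$.
\end{theorem}

So complex motivic homotopy theory at one prime sees all the other primes:

\begin{corollary}
Let $k=\C$.

(i) For integers $m_1,\dots,m_n>1$ prime to $\ell$, the map $b(m_1)\wedge\dots\wedge b(m_n)$ is nilpotent if and only if $\gcd(m_1,\dots,m_n)=1$.

(ii) Let $\K\to R$ be a map of ring spectra, and assume that external products of non-zero classes in the $R$-cohomology of smooth projective varieties are non-zero. Then $R$ detects the non-nilpotent map $b(p)$ for at most one prime $p\neq\ell$.
\end{corollary}
\begin{proof}
(i) If the greatest common divisor is $1$, apply Theorem \ref{thmA}(i). Otherwise extend to $\C$ the $p$-adic valuation for a common prime factor $p$, and apply Theorem \ref{thmA}(ii). Part (ii) follows because $b(p)\wedge b(q)$ is nilpotent for $p\neq q$.
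\end{proof}

For $\ell=2$ the curves $C_\lambda$ are elliptic, and we obtain a complete nilpotence theorem for products of elliptic curves. We say that an elliptic curve $E$ is of \emph{toric type} at $v$ if
$$v(j(E))\leq 0\quad\text{and}\quad v(j(E))<v(2).$$
This means that $E$ has multiplicative reduction, or ordinary reduction in residue characteristic $2$. In that case there is a canonical non-zero character $\chi_v:H^1(E,\Z/2)\to\Z/2$, see Lemma \ref{toric}. Otherwise we put $\chi_v=0$. For $A=E_1\times\dots\times E_r$, define a ring homomorphism
$$\rho_v:H^*(A,\Z/2)\to\F_2[u_1,\dots,u_r]/(u_1^2,\dots,u_r^2)$$
by $\rho_v(y)=\chi_v(y)u_i$ for $y\in H^1(E_i,\Z/2)$.

\begin{theorem}\label{thmB}
Let $\ell=2$, and let $A$ be a product of elliptic curves over $k$. A class $x\in H^n(A,\Z/2)$ is nilpotent if and only if $\rho_v(x)=0$ for all valuations $v$ of $k$.
\end{theorem}

The maps $\rho_v$ thus play the role which the Morava $K$-theories have in \cite{HS}. Here is a special case in classical terms.

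\begin{corollary}\label{corB}
Let $E$ be an elliptic curve over $k$, where $\mathrm{char}(k)\neq 2$. The following are equivalent.

(i) The map $H^n(E^n,\Z/2)\to H^n(k(E^n),\Z/2)$ is zero for some $n\geq1$.

(ii) This map is zero for all large $n$.

(iii) Either $\mathrm{char}(k)=0$ and $j(E)^N/2$ is an algebraic integer for some $N\geq1$, or $\mathrm{char}(k)=p>0$ and $j(E)\in\overline\F_p$.
\end{corollary}

For example, over $\C$ these conditions hold for $j=2$, and fail for $j=1$ and for $j=2/3$.

The non-vanishing halves of these results are old in substance. Gabber \cite{CT} showed by degeneration that cup products on products of generic elliptic curves survive in the function field. Bloch and Esnault \cite{BE} proved non-vanishing from ordinary reduction at $\ell$, and Farb, Kisin and Wolfson \cite{FKW} removed ordinarity in degrees which are small compared with $\ell$. The new content is the converse: for high powers of elliptic curves at the prime $2$, degeneration and ordinary reduction are the only obstructions to vanishing. The earlier vanishing results of this kind known to us are those of Schoen \cite{Sc} and Scavia--Suzuki \cite{SS}, in degree three for the Fermat cubic over finite fields. Their methods are different from ours.

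Finally, we turn to thick ideals in the category $\DM(k,\Z/2)$ of Voevodsky motives. Let $M_\lambda$ be the summand $h_1(C_\lambda)$ of the motive of $C_\lambda$, and let $C\tau$ be the cone of $\tau$. In Section \ref{sec5} we attach to $b(\lambda)$ an explicit geometric motive $X_\lambda$.

\begin{theorem}\label{thmC}
Let $\ell=2$. The motive $M_{\lambda_1}\otimes\dots\otimes M_{\lambda_n}\otimes C\tau$ lies in the thick ideal generated by $X_{\lambda_1},\dots,X_{\lambda_n}$ if and only if the $\lambda_i$ generate the unit ideal of $\Z[\lambda_1/16,\dots,\lambda_n/16]$.
\end{theorem}

These results do not amount to a nilpotence theorem for all of $\SH(k)$, nor to a classification of all thick ideals. We describe what is left open at the end of the article.

\section{On smash nilpotence in the zero line}

By a function field we mean a finitely generated extension of $k$. We write $\kM_*(K)=K^M_*(K)/\ell$. As $-1$ is an $\ell$-th power, we have $\{-1\}=0$ and $\{a,a\}=0$. For function fields $K$ and $L$, the ring $K\otimes_kL$ is a domain, and we write $KL$ for its fraction field. For $x\in\kM_*(K)$ and $y\in\kM_*(L)$, let $x\wedge y\in\kM_*(KL)$ be the product of their images. This agrees with the smash product of the introduction, so the following question is one about fields.

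\begin{question}\label{question}
For which homogeneous $x\in\kM_*(K)$ is $x^{\wedge m}=0$ for some $m$?
\end{question}

As in commutative algebra, it helps to work modulo a prime. The following notion is a variant of the cycle submodules of Rost \cite{Ro}; compare also \cite{Vi}.

\begin{definition}
An \emph{ideal} $\fa$ assigns a graded ideal $\fa(K)\subset\kM_*(K)$ to each function field $K$, compatibly with restriction along $k$-embeddings and with transfer along finite extensions. An ideal $\fp$ is \emph{prime} if $1\notin\fp(k)$ and, for homogeneous $x$ and $y$, the relation $x\wedge y\in\fp$ implies $x\in\fp$ or $y\in\fp$.
\end{definition}

\begin{lemma}\label{primes}
A homogeneous class is nilpotent if and only if it lies in every prime.
\end{lemma}
\begin{proof}
A nilpotent class clearly lies in every prime. Let $x$ be non-nilpotent. By Zorn's lemma there is an ideal $\fp$ which is maximal among those containing no $x^{\wedge m}$. We show that it is prime.

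For homogeneous $y\in\kM_*(K)$, let $(y)(L)$ consist of the sums of classes $N_{L'/L}(\iota(y)\cdot u)$, where $L'/L$ is finite, $\iota:K\to L'$ is a $k$-embedding and $u\in\kM_*(L')$. The base change and projection formulas for the transfer \cite{Ro} show that $(y)$ is an ideal. They also show that $N(a)\wedge N(a')=N(a\wedge a')$, whence $(y)\wedge(z)\subset(y\wedge z)$.

If $y,z\notin\fp$, then by maximality $\fp+(y)$ and $\fp+(z)$ contain smash powers of $x$. So does $\fp+(y\wedge z)$, and therefore $y\wedge z\notin\fp$.
\end{proof}

We now prove non-vanishing. The argument is a form of those in \cite{CT} and \cite{BE}, for valuations of arbitrary rank.

\begin{proposition}\label{nonvan}
Let $\lambda_1,\dots,\lambda_N$ be small at $v$, and let $K$ be the function field of $C_{\lambda_1}\times\dots\times C_{\lambda_N}$. Then the $2^N$ symbols $\{w_{j_1},\dots,w_{j_s}\}$ with $j_1<\dots<j_s$ are linearly independent in $\kM_*(K)$.
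\end{proposition}
\begin{proof}
Let $\kappa$ be the residue field and $\Gamma$ the value group of $v$, and put $\pi=1-\zeta$. Equip $k(w_1,\dots,w_N)$ with the Gauss valuation for the coordinates $u_j=w_j/\sqrt{\lambda_j}$. Its value group is $\Gamma$ and its residue field is $\kappa(\bar u_1,\dots,\bar u_N)$. Let $L$ be the henselization if $\mathrm{char}(\kappa)\neq\ell$, and the strict henselization otherwise.

If $a\in L$ satisfies $v(a)>0$ and $v(a)\geq\ell v(\pi)$, then $1-a$ is an $\ell$-th power in $L$. For $\mathrm{char}(\kappa)\neq\ell$ this is Hensel's lemma. Otherwise $v(\ell)=(\ell-1)v(\pi)>0$. The equation $(1+\pi y)^\ell=1-a$, divided by $\pi^\ell$, is then monic with integral coefficients. Its reduction has the form $y^\ell+cy+d=0$ with $c\neq0$. This is separable, so there is a solution in $L$.

Both $w_j$ and $\lambda_j/w_j$ have value $v(\lambda_j)/2$. Hence $K$ embeds into $L$ over $k(w_1,\dots,w_N)$.

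The unit group of the valuation ring of $k$ is divisible, so $v:k^\times\to\Gamma$ has a homomorphic section $\sigma$. For $f\in L^\times$ let $\mathrm{sp}(f)$ be the residue class of $f/\sigma(v(f))$. For $f\neq1$, the pair $(\mathrm{sp}(f),\mathrm{sp}(1-f))$ has one of the forms $(a,1)$, $(1,a)$, $(a,-a)$, $(a,1-a)$. So $\mathrm{sp}$ induces a ring homomorphism from $\kM_*(L)$ to the mod $\ell$ Milnor ring of the residue field of $L$. It sends $\{w_j\}$ to $\{\bar u_j\}$.

The symbols in the $\bar u_j$ are linearly independent. This follows from iterated tame symbols if $\mathrm{char}(\kappa)\neq\ell$. If $\mathrm{char}(\kappa)=\ell$, apply $d\log$ and note that the $d\bar u_j$ remain linearly independent over the separable closure.
\end{proof}

Applying this to the list $\lambda_1,\dots,\lambda_n$ repeated $m$ times proves Theorem \ref{thmA}(ii).

\section{A Nullstellensatz for symbols}

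Our aim is to convert a polynomial identity among the $\lambda_i$ into the vanishing of a symbol. Given $w_1,\dots,w_n$ and $S\subset\{1,\dots,n\}$, we put $w_S=\prod_{j\in S}w_j$. For $\ell=2$, the next lemma is the familiar fact that an isotropic Pfister form has trivial symbol.

\begin{lemma}\label{multi}
Let $L\supset k$ be a field and $w_1,\dots,w_n\in L^\times$. Let $P=\sum_Sc_Sw_S$, where the $c_S$ are $\ell$-th powers in $L$, not all zero. If $\Pi=\{w_1,\dots,w_n\}$ is non-zero in $\kM_n(L)$, then $P\neq0$ and $\Pi\cdot\{P\}=0$.
\end{lemma}
\begin{proof}
We use induction on $n$, the case $n=0$ being clear. Write $\Pi=\Pi'\cdot\{w_n\}$ and $P=P_0+w_nP_1$, where $P_0$ and $P_1$ are expressions of the same kind in $w_1,\dots,w_{n-1}$. Note that $\Pi'\neq0$. If all coefficients of $P_0$ or of $P_1$ vanish, the claim follows from the inductive hypothesis and $\{w_n,w_n\}=0$.

Otherwise $P_i\neq0$ and $\Pi'\cdot\{P_i\}=0$ for $i=0,1$. Put $u=-w_nP_1/P_0$. Then $\Pi'\cdot\{u\}=\Pi\neq0$, so $u\neq1$ and $P=P_0(1-u)\neq0$. Finally,
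$$\Pi\cdot\{P\}=\Pi\cdot\{P_0\}+\Pi'\cdot\{u,1-u\}=0.\qedhere$$
\end{proof}

Here is the simplest application. On $C_\lambda\times C_\mu$ we have
$$(1-w_1)(1-w_2)+(1-\lambda/w_1)\,w_1+(1-\mu/w_2)\,w_2-w_1w_2=1-\lambda-\mu ,$$
and the four coefficients on the left are $\ell$-th powers. Thus $b(\lambda)\wedge b(1-\lambda)=0$. In general we encode a polynomial by paths in a cube, much as Valiant \cite{Va} encodes it by a determinant.

\begin{proposition}\label{null}
Let $\mu_1,\dots,\mu_N\in k\setminus\{0,1\}$. Suppose that $\{1,\dots,N\}$ is partitioned into blocks $T$, each with at least three elements, and that there are signs $\epsilon_T=\pm1$ with
$$\sum_T\epsilon_T\,\mu_T=1,\qquad\text{where }\mu_T=\prod_{j\in T}\mu_j .$$
Then $b(\mu_1)\wedge\dots\wedge b(\mu_N)=0$.
\end{proposition}
\begin{proof}
Let $L$ be the function field of $\prod_jC_{\mu_j}$. For every $S\subset\{1,\dots,N\}$ we define an element $z_S=c_Sw_S$, where $c_S$ is a product of factors $1-w_j$ and $1-\mu_j/w_j$. In particular $c_S$ is a non-zero $\ell$-th power.

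First consider one block $T$, and label its elements $1,\dots,d$ for the moment. Put $D_i=\{1,\dots,i\}$ and $U_i=\{i,\dots,d\}$, so that $D_0=\emptyset$ and $D_d=U_1=T$. Define
$$z_{D_i}=(1-\mu_i/w_i)\,w_{D_i}=w_{D_i}-\mu_iw_{D_{i-1}}\qquad(1\leq i\leq d).$$
Define
$$z_{U_i}=(1-w_{i-1})\,w_{U_i}=w_{U_i}-w_{U_{i-1}}$$
for $2\leq i\leq d$ if $\epsilon_T=1$, and for $2\leq i\leq d-2$ if $\epsilon_T=-1$. In the second case, also define
$$z_{U_d}=(1-w_{d-1})(1-w_{d-2})\,w_d=w_{U_d}-w_{U_{d-1}}-w_{\{d-2,d\}}+w_{U_{d-2}} .$$
No set has been used twice. If $\epsilon_T=-1$, the sets $U_{d-1}$ and $\{d-2,d\}$ have not been used.

Do this for each block, and let $e(T)$ denote the last element of $T$. Put
$$z_\emptyset=\prod_T(1-w_{e(T)}),$$
and put $z_S=w_S$ for all remaining sets $S$.

Let $V\subset L$ be the $k$-linear span of the $z_S$ with $S\neq\emptyset$. Modulo $V$, the elements $z_{D_i}$ give $w_T\equiv\mu_T$, and the elements $z_{U_i}$ give $w_{e(T)}\equiv\epsilon_Tw_T$. Moreover $w_S\equiv0$ whenever $S$ meets more than one block. Therefore
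$$z_\emptyset\equiv1-\sum_Tw_{e(T)}\equiv1-\sum_T\epsilon_T\mu_T=0 .$$
So there is a relation $\sum_Sa_Sc_Sw_S=0$ with $a_S\in k$ and $a_\emptyset=1$. All $a_Sc_S$ are $\ell$-th powers, and Lemma \ref{multi} shows that $\{w_1,\dots,w_N\}=0$.
\end{proof}

We will use Chevalley's theorem in the following form \cite[Section 3.1]{EP}. If $I$ is a proper ideal in a subring $B\subset k$, then there is a valuation of $k$ which is non-negative on $B$ and positive on $I$.

\begin{proof}[Proof of Theorem \ref{thmA}(i) and (iii)]
In the situation of (i) we have $1=Q(\lambda_1,\dots,\lambda_n)$ for an integer polynomial $Q$ without constant term. Replacing $Q$ by $Q^3$, we may assume that all its monomials have degree at least three. Write $Q$ as a sum of monomials with coefficients $\pm1$, allowing repetitions. By Proposition \ref{null}, a smash product of copies of the $b(\lambda_i)$ vanishes. Up to a permutation of the factors, this product divides a smash power of $b$.

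For (iii), suppose that the hypothesis of (i) fails. By Chevalley's theorem there is a valuation with $v(\lambda_i)>0$ for all $i$. In positive characteristic $1-\zeta$ is a root of unity, so all $\lambda_i$ are small at $v$. Hence the hypothesis of (i) or that of (ii) always holds, and both converses follow.
\end{proof}

\section{Relating nilpotence on elliptic curves to their reduction}

From now on $\ell=2$. For $\mu\in k\setminus\{0,1\}$, let $E_\mu$ be the Legendre curve
$$y^2=x(x-1)(x-\mu).$$
The non-zero classes in $H^1(E_\mu,\Z/2)\subset\kM_1(k(E_\mu))$ are
$$\beta=\{x\},\qquad\gamma=\{x-1\}=\{1-\mu/x\},\qquad\beta+\gamma=\{x-\mu\}.$$
They correspond to the three ways of dividing the branch points $0,\mu,1,\infty$ into two pairs. The class $\gamma$ belongs to the division $\{0,\mu\},\{1,\infty\}$. Setting $w=x$ identifies $k(C_\mu)$ with $k(E_\mu)(\sqrt{x-1})$. So $C_\mu\to E_\mu$ is the double covering which kills $\gamma$, and $b(\mu)$ is the pullback of $\beta$.

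\begin{lemma}\label{toric}
An elliptic curve $E$ is of toric type at $v$ if and only if $E\cong E_\mu$ for some $\mu$ which is small at $v$. In this case the class $\gamma\in H^1(E,\Z/2)$ does not depend on the choice of such a presentation.
\end{lemma}
\begin{proof}
We have
$$j(E_\mu)=2^8\,\frac{(1-\mu+\mu^2)^3}{\mu^2(1-\mu)^2}.$$
If $v(\mu)>0$, then $v(j)=2(v(16)-v(\mu))$. In that case $E_\mu$ is of toric type exactly when $\mu$ is small. If none of the six Legendre parameters of $E$ has positive value, then $\mu$ and $1-\mu$ are units. Then $v(j)\geq8v(2)$, and $E$ is not of toric type.

Finally, suppose that $v(\mu)>0$. A reordering of the branch points gives a parameter of positive value only if it preserves the division $\{0,\mu\},\{1,\infty\}$.
\end{proof}

We define $\chi_v$ by $\chi_v(\gamma)=0$ and $\chi_v(\beta)=1$.

We have to show that every prime produces a valuation at which the relevant curves are of toric type. Theorem \ref{thmA}(i) will give the valuation. The next two lemmas give the sharp bound in residue characteristic $2$, and they let us pass from the special classes $b(\lambda)$ to arbitrary ones.

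\begin{lemma}\label{cubic}
On $E_\mu$ we have $\beta\wedge\gamma=\gamma\wedge\beta$ and $\beta\wedge\gamma\wedge(\beta+\gamma)=0$.
\end{lemma}
\begin{proof}
Let $F\supset k$ be a field. The classes $\beta$ and $\gamma$ define the homomorphisms $E_\mu(F)\to F^\times/F^{\times2}$ of $2$-descent \cite[X.1.4]{Si}. Let $P,Q\in E_\mu(F)$ be points which are not $2$-torsion and have distinct $x$-coordinates, and put $\delta=x(P)-x(Q)$. For $a\in\{0,1,\mu\}$, the elements $(x(P)-a)/\delta$ and $-(x(Q)-a)/\delta$ add up to $1$. Hence
$$\{x(P)-a,\ x(Q)-a\}=\{(x(P)-a)(x(Q)-a),\ \delta\}.$$
Sum over $a$. The right hand side vanishes by the equation of $E_\mu$, and we obtain the well-known relation
\begin{equation}\label{weil}
\{\beta(P),\gamma(Q)\}=\{\gamma(P),\beta(Q)\}.
\end{equation}
For generic $P$ and $Q$ this is the first claim.

Two-fold Pfister forms with the same symbol are isometric \cite[III.2.5]{Lam}. So \eqref{weil} lifts to the Witt ring:
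$$\pf{\beta(P),\gamma(Q)}=\pf{\gamma(P),\beta(Q)}\quad\text{in }W(F).$$
As $-1$ is a square, $W(F)$ has characteristic $2$ and $\pf{ab}=\pf a+\pf b+\pf{a,b}$. Let $F=k(E_\mu^3)$, with generic point $(P_1,P_2,Q)$. Adding the relations for $P=P_1$, $P=P_2$ and $P=P_1+P_2$ gives
$$\pf{\beta(P_1),\beta(P_2),\gamma(Q)}=\pf{\gamma(P_1),\gamma(P_2),\beta(Q)}.$$
Since $\kM_3(F)\cong I^3(F)/I^4(F)$ by \cite{OVV}, we get $\beta\wedge\beta\wedge\gamma=\gamma\wedge\gamma\wedge\beta$. By the first claim these products do not depend on the order of their factors. Their sum is therefore $\beta\wedge\gamma\wedge(\beta+\gamma)$, which is zero.
\end{proof}

\begin{lemma}\label{lift}
Let $\fp$ be a prime. If $\gamma\in\fp$ and $\beta\notin\fp$ on $E_\mu$, then $b(\mu)\notin\fp$.
\end{lemma}
\begin{proof}
Let $F=k(E_\mu\times E_\mu)$, with generic point $(P,Q)$. Apply the common slot theorem for quaternion algebras \cite[III.4.13]{Lam} to \eqref{weil}. It gives $e\in F^\times$ with
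$$\{\beta(P),\gamma(Q)\}=\{e,\gamma(Q)\}=\{e,\beta(Q)\}=\{\gamma(P),\beta(Q)\}.$$
By the first equality, $e\cdot x(P)$ is the norm of an element $z$ of
$$F'=F(\sqrt{x(Q)-1})=k(E_\mu\times C_\mu).$$
The projection formula now gives
$$N_{F'/F}(\{z\}\cdot b(\mu))=\{e\cdot x(P),\beta(Q)\}=\gamma\wedge\beta+\beta\wedge\beta .$$
If $b(\mu)$ were in $\fp$, then $\beta\wedge\beta$ would be as well, contrary to $\beta\notin\fp$.
\end{proof}

For a prime $\fp$ we put
$$\Sigma(\fp)=\{\lambda\in k\setminus\{0,1\}\ :\ b(\lambda)\notin\fp\}.$$
Let $E$ be an elliptic curve with $H^1(E,\Z/2)\not\subset\fp$. By Lemma \ref{cubic}, exactly one of its three non-zero classes lies in $\fp$. Order the branch points so that this class is $\gamma$. Lemma \ref{lift} then shows:
\begin{equation}\label{star}
E\cong E_\mu\quad\text{with}\quad\gamma\in\fp,\quad\beta\notin\fp,\quad\mu\in\Sigma(\fp).
\end{equation}

\begin{proposition}\label{val}
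For every prime $\fp$ there is a valuation of $k$ at which all elements of $\Sigma(\fp)$ are small.
\end{proposition}
\begin{proof}
If $\Sigma(\fp)$ generated the unit ideal of $\Z[\Sigma(\fp)]$, then Theorem \ref{thmA}(i) would give a vanishing smash product of classes outside $\fp$. So by Chevalley's theorem there is a valuation $v$ which is positive on $\Sigma(\fp)$. If $v(2)=0$ we are done. Assume that $v(2)>0$.

We claim that each $\lambda\in\Sigma(\fp)$ has the form
\begin{equation}\label{landen}
\lambda=4z/(1+z)^2\quad\text{with}\quad z^2\in\Sigma(\fp).
\end{equation}
Choose $t$ with $t^2=1-\lambda$ and put $r=\sqrt{1-w}$. Then
$$1-\lambda/w=(t^2-r^2)/(1-r^2).$$
So $C_\lambda$ is the double covering of the $r$-line branched at $\pm1$ and $\pm t$. The class $b(\lambda)=\{1-r^2\}$ belongs to the division $\{1,-1\},\{t,-t\}$, and it is not in $\fp$. By Lemma \ref{cubic}, one of the other two classes is in $\fp$. After replacing $t$ by $-t$ if necessary, this is the class of $\{1,t\},\{-t,-1\}$.

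Put $z=(1-t)/(1+t)$. The coordinate $x=z(1-r)/(1+r)$ sends $1,t,-t,-1$ to $0,z^2,1,\infty$. Hence $C_\lambda\cong E_{z^2}$ with $\gamma\in\fp$ and $\beta\notin\fp$. Lemma \ref{lift} gives $z^2\in\Sigma(\fp)$. As $1-t^2=4z/(1+z)^2$, this proves \eqref{landen}, which is Landen's transformation.

Since $v(z)>0$, we obtain $v(\lambda)=v(4)+\frac12v(z^2)$. Iterating $n$ times yields
$$v(\lambda)>(1-2^{-n})\,v(16)\qquad\text{for all }n .$$
Let $\Delta$ be the convex subgroup of those values $g$ with $n|g|<v(2)$ for all $n$, and let $v'$ be the valuation $v$ modulo $\Delta$. The difference $v(16)-v(\lambda)$ is negative or lies in $\Delta$. Thus $v'(\lambda)\geq v'(16)>0$ for all $\lambda\in\Sigma(\fp)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}(iv)]
If $b$ is not nilpotent, then it lies outside some prime $\fp$ by Lemma \ref{primes}. All $\lambda_i$ then belong to $\Sigma(\fp)$, and Proposition \ref{val} applies. For the reformulation, observe that the $\lambda_i$ are small at $v$ exactly when $v$ is non-negative on $\Z[\lambda_1/16,\dots,\lambda_n/16]$ and positive on the $\lambda_i$. By Chevalley's theorem, such a $v$ exists if and only if the $\lambda_i$ generate a proper ideal of this ring.
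\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Let $A=E_1\times\dots\times E_r$, and suppose that $\rho_v(x)\neq0$. Let $I$ be the set of those $i$ for which $E_i$ is of toric type at $v$. For $i\in I$, write $E_i\cong E_{\mu_i}$ with $\mu_i$ small. Consider the morphism
$$f:\prod_{i\in I}C_{\mu_i}\to A$$
given by the double coverings on these factors and by constant maps to the others. As a section of $\underline k^M_*$, the class $f^*x$ is obtained from $\rho_v(x)$ by substituting $b(\mu_i)$ for $u_i$. By Proposition \ref{nonvan}, all its smash powers are non-zero. So $x$ is not nilpotent.

Conversely, let $x$ be non-nilpotent, and choose a prime $\fp$ not containing it. Let $J$ be the set of those $i$ with $H^1(E_i,\Z/2)\not\subset\fp$. For $i\in J$ choose a presentation $E_i\cong E_{\mu_i}$ as in \eqref{star}, with classes $\beta_i$ and $\gamma_i$. By Proposition \ref{val}, all these $\mu_i$ are small at one valuation $v$. So $\chi_v(\gamma_i)=0$ and $\chi_v(\beta_i)=1$ for $i\in J$.

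The ring $H^*(A,\Z/2)$ is generated in degree one. Hence, modulo $\fp$, the class $x$ is obtained from $\rho_v(x)$ by substituting $\beta_i$ for $u_i$ when $i\in J$, and $0$ for $u_i$ otherwise. As $x\notin\fp$, we conclude that $\rho_v(x)\neq0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corB}]
An element of $k$ has non-negative value at all valuations exactly when it is integral over the prime ring. In characteristic $0$, an algebraic integer has positive value at all places above $2$ exactly when one of its powers is divisible by $2$. So (iii) says that $E$ is not of toric type at any valuation.

If (iii) fails, Theorem \ref{thmB} gives a non-nilpotent class in $H^1(E,\Z/2)$, and (i) fails. If (iii) holds, it gives an $m$ with $\beta^{\wedge m}=\gamma^{\wedge m}=0$. Since $H^2(E,\Z/2)$ dies in $k(E)$, the image of $H^n(E^n,\Z/2)$ is spanned by smash products of $n$ copies of $\beta$ and $\gamma$. These vanish for $n\geq2m$, which gives (ii). Clearly (ii) implies (i).
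\end{proof}

\section{Relating valuations to thick ideals}\label{sec5}

A non-nilpotent element of $\pi_{**}(S)$ yields a proper thick ideal through its cone; see \cite[Theorem 2.15]{Ba} and \cite{Ho}. The source of $b(\lambda)$ is not invertible, so its cone is of no use here. We apply an idempotent to a tensor power instead, following the idea of J.~Smith \cite[Appendix C]{Ra}.

We work in $\DM(k,\Z/2)$ and put $G=\Z/2(1)[1]$. This object is invertible, and the symmetry of $G\otimes G$ is the identity. By the Beilinson--Lichtenbaum theorem \cite{Vo}, the cone $C\tau$ of $\tau:\Z/2(-1)\to\Z/2$ is $\K$. It is a commutative algebra in the heart of the homotopy $t$-structure.

The class $b(\lambda)$ comes from $H^{1,1}(C_\lambda,\Z/2)$, so it defines a morphism $M_\lambda\to G$, which we denote by the same symbol. The map $b$ of Theorem \ref{thmA} is nilpotent if and only if the morphism $b\otimes C\tau$ is $\otimes$-nilpotent, where now $b=\bigotimes_ib(\lambda_i)$. Choose a triangle
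$$N_\lambda\xrightarrow{\ \iota\ }M_\lambda\xrightarrow{\ b(\lambda)\ }G\xrightarrow{\ \partial\ }N_\lambda[1].$$
Let $c$ be the cyclic permutation of $N_\lambda^{\otimes3}$. Then $c+c^2$ is idempotent, and we define $X_\lambda$ to be its image.

We first need an integral form of Kimura finiteness \cite{Ki} for elliptic curves.

\begin{lemma}\label{kimura}
For an elliptic curve $E$, the element $\sum_{\sigma\in\Sigma_3}\sigma$ acts as zero on the integral Chow motive $h_1(E)^{\otimes3}$.
\end{lemma}
\begin{proof}
Let $q:E^3\to Y$ be the quotient map to the third symmetric power. The correspondence $\sum\sigma$ is the pullback of the diagonal of $Y$ under $q\times q$. The sum map $Y\to E$ is a $\mathbb P^2$-bundle. The divisor $h$ of triples containing the origin is a relative hyperplane class.

By the projective bundle formula, the diagonal of $Y$ is the direct image from $Y\times_EY$ of a class
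$$\sum_{a+a'\leq2}c_{a,a'}\,h_1^ah_2^{a'},\qquad c_{a,a'}\in CH^{2-a-a'}(E),$$
where $h_1$ and $h_2$ are the two pullbacks of $h$. Since $CH^2(E)=0$, every term is divisible by $h_1$ or $h_2$. Now $q^*h$ is the sum of the three coordinate divisors. So $\sum\sigma$ is a sum of cycles on $E^6$, each supported where one coordinate is the origin. Such a cycle is killed by the projector onto $h_1(E)$ in that coordinate.
\end{proof}

\begin{lemma}\label{kill}
We have $\mathrm{id}_{X_\lambda}\otimes b(\lambda)^{\otimes3}=0$.
\end{lemma}
\begin{proof}
We drop $\lambda$ from the notation. From $\partial\circ b=0$ and the triviality of the symmetry of $G\otimes G$ we get $\partial\otimes b=0$. If $f:Z\to N\otimes Z'$ satisfies $(\iota\otimes1)f=0$, then $f$ factors through $\partial[-1]\otimes1$. Hence $f\otimes b=0$.

Let $s$ be the symmetry of $N\otimes N$. By Lemma \ref{kimura}, the composite
$$N\otimes N\otimes M\xrightarrow{\iota\otimes\iota\otimes1}M^{\otimes3}\xrightarrow{\sum\sigma}M^{\otimes3}\xrightarrow{1\otimes1\otimes b}M\otimes M\otimes G$$
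is zero. As $b\iota=0$, only the two permutations fixing the last factor contribute. So $((\iota\otimes\iota)(1+s))\otimes b=0$. Applying the previous paragraph twice gives $(1+s)\otimes b^{\otimes3}=0$.

Write $c=s_1s_2$ as a product of two transpositions. Then
$$c+c^2=c\,\bigl((1+s_1)+s_1(1+s_2)\bigr),$$
and therefore $(c+c^2)\otimes b^{\otimes3}=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Put $M=\bigotimes_iM_{\lambda_i}$, and let $\mathcal J$ be the thick ideal generated by the $X_{\lambda_i}$. By Theorem \ref{thmA}(iv), we must show that $M\otimes C\tau\in\mathcal J$ if and only if $b\otimes C\tau$ is $\otimes$-nilpotent.

The geometric motives $Z$ with $\mathrm{id}_Z\otimes b^{\otimes m}=0$ for some $m$ form a thick ideal \cite[Section 2]{Ba}. It contains $\mathcal J$ by Lemma \ref{kill}. So if $M\otimes C\tau\in\mathcal J$, then $\mathrm{id}_{M\otimes C\tau}\otimes b^{\otimes m}=0$ for some $m$. Composing with $b:M\to G^{\otimes n}$ gives $b^{\otimes(m+1)}\otimes C\tau=0$.

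Conversely, assume that $b^{\otimes m}\otimes C\tau=0$. Let $I_i\subset\K$ be the image, in the heart of the homotopy $t$-structure, of the map
$$H_0(M_{\lambda_i}\otimes G^{-1}\otimes\K)\to\K$$
induced by $b(\lambda_i)$. Then $R_i=\K/I_i$ is a commutative algebra in the heart, hence in $\DM(k,\Z/2)$. The map $b(\lambda_i)\otimes R_i$ is zero as a map of $R_i$-modules. So there is an isomorphism of $R_i$-modules
$$N_{\lambda_i}\otimes R_i\cong(M_{\lambda_i}\oplus G[-1])\otimes R_i .$$
In the third tensor power over $R_i$, the three summands involving $M_{\lambda_i}$ exactly once are permuted freely by $c$. Hence a shifted twist of $M_{\lambda_i}\otimes R_i$ is a retract of $X_{\lambda_i}\otimes R_i$.

Now pass to the quotient of $\DM(k,\Z/2)$ by the localizing ideal generated by $\mathcal J$. There $M_{\lambda_i}\otimes R_i=0$, so $I_i\to\K$ becomes an equivalence after tensoring with $M$. The same then holds for the product map
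$$\phi:\ I_1^{\otimes m}\otimes\dots\otimes I_n^{\otimes m}\to\K ,$$
where all tensor products are taken over $\K$.

On the other hand, $\phi$ is already zero in $\DM(k,\Z/2)$. Indeed, its source is connective and its target lies in the heart, so it is determined by its effect on $H_0$. The $H_0$ of its source is a quotient of $H_0((M\otimes G^{-n})^{\otimes m}\otimes\K)$, and this maps to $\K$ by $b^{\otimes m}\otimes\K=0$.

Thus $M\otimes C\tau$ vanishes in the quotient. As it is compact, it lies in $\mathcal J$.
\end{proof}

In terms of the Balmer spectrum of geometric motives, consider the constructible subsets
$$U_\lambda=\mathrm{supp}(M_\lambda\otimes C\tau)\setminus\mathrm{supp}(X_\lambda).$$
Theorem \ref{thmC} says that finitely many $U_{\lambda_i}$ have a common point if and only if the $\lambda_i$ are small at a common valuation. Over $\C$, the sets $U_p$ for odd primes $p$ are non-empty and pairwise disjoint. By contrast, the spectrum of Tate motives with $\Z/2$-coefficients over an algebraically closed field has only two points \cite{Ga}.

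\medskip

What happens for other primes and other varieties? For odd $\ell$ in characteristic $0$, Theorem \ref{thmA} leaves one case undecided: there are valuations with all $v(\lambda_i)>0$, but each of them has residue characteristic $\ell$ and satisfies $v(\lambda_i)<2\ell\,v(1-\zeta)$ for some $i$. We expect $b$ to be nilpotent then, but we have no substitute for the transformation \eqref{landen}. For curves of higher genus, our argument lacks an analogue of \eqref{star}, which reduces all classes on an elliptic curve to the classes $b(\lambda)$. We do not know whether valuations answer Question \ref{question} for arbitrary function fields.

\end{document}
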